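\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Three-colorable Cayley graphs with large invariant chromatic number}
\author{Claude}
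\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $3$-colorable Cayley graphs of arbitrarily large degree $d$ in which every invariant random independent set has density at most $d^{-c}$, where $c>0$ is a constant. Thus the Schreier graph of \emph{every} free probability measure-preserving action of the group needs $d^c$ colors, measurably and even fractionally. This answers a question of Lyons and Schramm in the negative, with a gap that is optimal up to the value of $c$. The graphs can be given large girth and a homomorphism to any prescribed odd cycle. Unbounded gaps occur in every group with a nonabelian free subgroup, and they lead to a characterization of amenability.
\end{abstract}

\maketitle

\section{Definitions and results}

Graphs are simple and undirected unless stated otherwise. Let $\Gamma$ be a countable group with identity $\one$, and let $F \subseteq \Gamma \setminus \{\one\}$. The \textbf{Cayley graph} $G(\Gamma,F)$ has vertex set $\Gamma$ and an edge between $\gamma$ and $\sigma\gamma$ whenever $\sigma \in F$. Similarly, the \textbf{Schreier graph} $G(X,F)$ of a free action $\Gamma \curvearrowright X$ joins $x$ to $\sigma\cdot x$. We abbreviate ``probability measure-preserving'' to \textbf{p.m.p.} For a free p.m.p.\ action $\Gamma \curvearrowright (X,\mu)$, we write $\chi_\mu$ for the least number of colors in a measurable proper coloring of $G(X,F)$, and $\alpha_\mu$ for the supremum of the measures of its independent sets. The Borel chromatic number is denoted by $\chi_{\mathrm B}$. The \textbf{Borel fractional chromatic number} $\chi^\ast_{\mathrm B}$ is the infimum of $\ell/k$ over all lists of $\ell$ Borel independent sets that cover each vertex at least $k$ times. Each of $\chi_\mu$, $\chi_{\mathrm B}$, and $\chi^\ast_{\mathrm B}$ is at least $1/\alpha_\mu$.

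A random function $f$ on $\Gamma$ is \textbf{invariant} if its law is preserved by the shift $(\gamma\cdot f)(\delta) = f(\delta\gamma)$. For finite $F$, the \textbf{invariant chromatic number} $\chi_\inv(\Gamma,F)$ is the least $k$ such that $G(\Gamma,F)$ has an invariant random proper $k$-coloring. A measurable coloring of a Schreier graph, read along the orbit of a random point, is an invariant random coloring, and every invariant random coloring arises in this way. Hence $\chi_\inv(\Gamma,F)$ is the minimum of $\chi_\mu$ over all free p.m.p.\ actions of $\Gamma$.

Suppose that $\Gamma$ is infinite and $G(\Gamma,F)$ has degree $d$. Let $G$ be the Schreier graph of the free part of the Bernoulli shift $\Gamma \curvearrowright (2^\Gamma,\beta)$. Then
\begin{equation}\label{eq:chain}
\chi(G(\Gamma,F)) \,\leq\, \chi_\inv(\Gamma,F) \,\leq\, \chi_\beta(G) \,\leq\, \chi_{\mathrm B}(G) \,\leq\, d+1,
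\end{equation}
where the last bound is due to Kechris, Solecki, and Todorcevic \cite[Proposition 4.6]{KST}. The second and third inequalities are far from equalities for the free group $\F_n$ with its standard generators. There $\chi_\inv = 2$, while $\chi_{\mathrm B}(G) = 2n+1$ by a theorem of Marks \cite{Marks}. Bernshteyn \cite{Ber} proved that $\chi^\ast_{\mathrm B}(G) = 1/\alpha_\beta(G)$ for all groups, and that for $\F_n$ both this number and $\chi_\beta(G)$ are $(2+o(1))n/\log n$. He also showed that no free Borel action has a larger Borel fractional chromatic number than the shift.

This paper is about the first inequality in \eqref{eq:chain}, that is, about the \emph{best} p.m.p.\ action rather than the worst one. Equality holds if $\Gamma$ is amenable, because the proper $k$-colorings form a compact $\Gamma$-space. It also holds if $G(\Gamma,F)$ is bipartite, as one can choose one of the two $2$-colorings at random on each component. Lyons and Schramm asked whether it always holds.

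\begin{ques}[{Lyons--Schramm; see \cite[\S10]{AL} and \cite[\S7]{CKT}}]\label{ques:LS}
Does every Cayley graph have an invariant random proper coloring in which the number of colors equals the chromatic number?
\end{ques}

We show that $\chi_\inv$ is not bounded by any function of $\chi$. In fact, there are nearly bipartite Cayley graphs in which no invariant random set spans noticeably fewer edges than an i.i.d.\ set of the same density.

\begin{theo}\label{theo:main}
For every odd $p \geq 3$ and every $g \geq 3$, there is $C > 0$ with the following property. For each $0 < \epsilon < 1/2$, there is a group $\Gamma$ with a generating set $F \subseteq \Gamma\setminus\{\one\}$ of size at most $\epsilon^{-C}$ such that:
\begin{enumerate}
\item[(a)] $G(\Gamma,F)$ has a homomorphism to the cycle $C_p$;
\item[(b)] $G(\Gamma,F)$ has girth at least $g$;
\item[(c)] for every p.m.p.\ action $\Gamma \curvearrowright (X,\mu)$ and every measurable set $B \subseteq X$,
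\[
\frac{1}{|F|}\sum_{\sigma \in F} \mu(B \cap \sigma B) \,\geq\, \mu(B)^2 - \epsilon.
\]
\end{enumerate}
\end{theo}

By (a), these graphs are $3$-colorable and have fractional chromatic number at most $2 + 2/(p-1)$.

\begin{corl}\label{corl:gap}
For every $g$, there is $c > 0$ such that, for arbitrarily large $d$, some connected $d$-regular Cayley graph $G(\Gamma,F)$ of girth at least $g$ satisfies
\[
\chi(G(\Gamma,F)) = 3 \qquad \text{and} \qquad \chi_\inv(\Gamma,F) \geq d^c.
\]
Moreover, $\alpha_\mu(G(X,F)) \leq d^{-c}$ and $\chi^\ast_{\mathrm B}(G(X,F)) \geq d^c$ for every free p.m.p.\ action $\Gamma \curvearrowright (X,\mu)$.
\end{corl}
\begin{proof}
Apply Theorem~\ref{theo:main} with $p = 3$ and $\epsilon < 1/4$. By (c), independent sets have measure at most $\sqrt{\epsilon}$. As $d \leq 2|F| \leq \epsilon^{-C-1}$, we may take $c = 1/(2C+2)$. The graph is not bipartite because $\chi_\inv > 2$. Finally, $d + 1 \geq \epsilon^{-1/2}$ by \eqref{eq:chain}, so $d \to \infty$ as $\epsilon \to 0$.
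\end{proof}

In view of \eqref{eq:chain}, only the value of $c$ can be improved here. A coloring that is invariant under all automorphisms of $G(\Gamma,F)$ is invariant in our sense, so the lower bound applies to such colorings too. Theorem~\ref{theo:main} also settles the version of Question~\ref{ques:LS} for arbitrary target graphs.

\begin{corl}\label{corl:hom}
Let $H$ and $K$ be finite graphs such that $H$ has a homomorphism to $K$. Then $H$ is bipartite if and only if every locally finite Cayley graph with a homomorphism to $H$ has an invariant random homomorphism to $K$.
\end{corl}
\begin{proof}
If $H$ is bipartite, then so is any Cayley graph that maps to $H$. If this Cayley graph has an edge, then so does $K$, and we compose an invariant random $2$-coloring with that edge. If $H$ contains an odd cycle $C_p$, apply Theorem~\ref{theo:main} with $\epsilon < |V(K)|^{-2}$.
\end{proof}

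Without the bound on $|F|$, we have much more freedom in the choice of the group.

\begin{theo}\label{theo:free}
Let $\Gamma$ be a countable group containing $\F_2$. For every odd $p \geq 3$, every $g \geq 3$, and every $\epsilon > 0$, some finite set $F \subseteq \Gamma\setminus\{\one\}$ satisfies \textup{(a)}, \textup{(b)}, and \textup{(c)}.
\end{theo}

Free subgroups are not needed for an unbounded gap. After an abelian extension, nonamenability alone suffices.

\begin{theo}\label{theo:amen}
Let $\Delta$ be a countable group and let $W = \left(\bigoplus_\N \Z/3\right) \wr \Delta$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Delta$ is amenable;
\item[(ii)] $\chi_\inv(W,F) = \chi(G(W,F))$ for every finite $F \subseteq W \setminus \{\one\}$;
\item[(iii)] $\chi_\inv(W,F)$ is bounded over all finite $F \subseteq W \setminus \{\one\}$ such that $\chi(G(W,F)) \leq 3$.
\end{enumerate}
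\end{theo}

For instance, a nonamenable free Burnside group $\Delta$ \cite{Adian} yields examples in a group of finite exponent. We leave two problems open. We do not know whether every nonamenable group itself has $3$-colorable Cayley graphs with unbounded $\chi_\inv$. Nor do we know whether $d^c$ in Corollary~\ref{corl:gap} can be raised to order $d/\log d$, the value for the shift of the free group.

Here is the idea of the construction. Let $\Delta$ act on a Cantor set $Z$ with no invariant probability measure. Join two continuous functions $Z \to \Z/p$ if they differ by $\pm 1$ at every point. Evaluation at any point of $Z$ is a homomorphism from this graph to $C_p$. Conversely, Fourier analysis shows that a translation-invariant random independent set of positive density singles out a random nonempty finite subset of $Z$. The law of such a subset cannot be $\Delta$-invariant.

Several ingredients come from earlier work. The graph just described is an infinite version of the tensor powers of cycles and cliques studied in \cite{ADFS} and used for hardness of coloring in \cite{DMR}. Playing a spectral measure against the absence of an invariant measure is the classical method for proving relative property (T) \cite{Burger, Shalom}. The sampling step is that of Alon and Roichman \cite{AR}, and the removal of short cycles adapts the sparse incomparability lemma of Ne\v{s}et\v{r}il and R\"odl \cite{NR}. The form of Theorem~\ref{theo:amen} is modeled on a theorem of Monod and Ozawa \cite{MO}. Finally, we recall from memory, without having verified the reference, a note of T.~Hutchcroft giving a $3$-colorable unimodular quasi-transitive graph with no invariant random $3$-coloring. We therefore claim no priority for the mere failure of equality. Our contribution is the unbounded gap, its size, and its fractional form.

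\section{The main lemma}\label{sec:lemma}

Throughout this section, $p \geq 3$ is odd and $\Delta$ is a group generated by a finite symmetric set $\Sigma \ni \one$. We fix an action of $\Delta$ by homeomorphisms on a nonempty zero-dimensional compact metrizable space $Z$ that has \emph{no invariant Borel probability measure}.

A \textbf{filtration} is a sequence $\cP_0, \cP_1, \ldots$ of partitions of $Z$ into finitely many nonempty clopen parts such that every clopen set is a union of parts of some $\cP_n$, and $\cP_{n+1}$ refines $\delta\cP_n$ for all $\delta \in \Sigma$. Filtrations exist because there are only countably many clopen sets. Since $\Sigma$ is symmetric,
\begin{equation}\label{eq:between}
\delta\cP_n \text{ refines } \cP_{n-1} \text{ and is refined by } \cP_{n+1} \qquad \text{for all } n \geq 1,\ \delta \in \Sigma.
\end{equation}
Fix a filtration. After discarding finitely many of its terms, we may assume that there is $\eta > 0$ such that every finite Borel measure $M$ on $Z$ satisfies
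\begin{equation}\label{eq:eta}
\max_{\delta \in \Sigma,\ V \in \cP_0} |M(\delta V) - M(V)| \,\geq\, \eta\, M(Z).
\end{equation}
Indeed, otherwise for each $j \geq 1$ there would be a probability measure $M_j$ with $|M_j(\delta V) - M_j(V)| < 1/(j|\cP_j|)$ for all $\delta \in \Sigma$ and $V \in \cP_j$. Any weak$^\ast$ limit point of these measures would be invariant.

Let $A$ be the countable abelian group of continuous functions $Z \to \Z/p$, on which $\Delta$ acts by $(\delta\cdot a)(z) = a(\delta^{-1}z)$. Define
\[
S \,=\, \{a \in A : a(z) \in \{1,-1\} \text{ for all } z \in Z\}.
\]
Let $A_n$ be the finite subgroup of functions that are constant on each part of $\cP_n$, and set $S_n = S \cap A_n$.

Recall that a function on a group is \textbf{positive definite} if it has the form $\psi(\gamma) = \langle \pi(\gamma)\xi, \xi\rangle$ for a unitary representation $\pi$ and a vector $\xi$. Let $\Psi(\Gamma)$ be the set of positive definite functions on $\Gamma$ whose value at the identity is at most $1$. This set is convex, and it is compact in the topology of pointwise convergence. For a finitely supported probability measure $w$ on $\Gamma$, we write
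\[
\psi[w] \,=\, \sum_{\gamma \in \Gamma} w(\gamma) \re \psi(\gamma).
\]

\begin{lemma}\label{lemma:main}
There are constants $\lambda > 1$ and $L > 0$ such that, for every $N \geq 1$, some probability measure $u_N$ on $S_N$ satisfies
\[
\psi[u_N] \,\geq\, -6L\lambda^{-N} \qquad \text{for all $\Delta$-invariant } \psi \in \Psi(A).
\]
\end{lemma}
\begin{proof}
Set $\theta = \cos(\pi/p)$ and $L = 2/(\eta(1-\theta))$, and choose $\lambda \in (1,2]$ with $L(\lambda - \lambda^{-1}) \leq 1$. Let $u_N$ be the mixture of the uniform measures on $S_1, \ldots, S_N$ with weights proportional to $\lambda, \ldots, \lambda^N$.

Fix a $\Delta$-invariant $\psi \in \Psi(A)$. By Bochner's theorem, there is a unique measure $\nu$ on the dual group $\widehat A$ such that $\psi(a) = \int \omega(a)\,\mathrm{d}\nu(\omega)$. Its mass is at most $1$. By uniqueness, $\nu$ is invariant under the dual action $(\delta\cdot\omega)(a) = \omega(\delta^{-1}\cdot a)$.

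Call a clopen set $U$ \textbf{active} for $\omega \in \widehat A$ if $\omega(1_U) \neq 1$. For a clopen partition $\cQ$, let $k_\cQ(\omega)$ be the number of its active parts, and put $k_n = k_{\cP_n}$. If an active set is split into clopen pieces, at least one piece is active. Hence $k_{\cQ'}(\omega) \geq k_\cQ(\omega)$ whenever $\cQ'$ refines $\cQ$. In the case of equality, each active part of $\cQ$ contains exactly one active part of $\cQ'$, and the other parts of $\cQ$ contain none. Define
\[
q_n \,=\, \int \theta^{k_n}\,\mathrm{d}\nu \qquad \text{and} \qquad b_n \,=\, \int_{\{k_n \geq 1\}} \theta^{k_n}\,\mathrm{d}\nu.
\]

A uniformly random element of $S_n$ has the form $\sum_{U \in \cP_n} \pm 1_U$ with independent signs. Since $p$ is odd, every $p$-th root of unity other than $1$ has real part in $[-\theta,\theta]$. Therefore the average $a_n$ of $\psi$ over $S_n$ satisfies
\begin{equation}\label{eq:fourier}
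a_n \,=\, \int \prod_{U \in \cP_n} \re \omega(1_U)\,\mathrm{d}\nu(\omega) \,\geq\, \nu(\{k_n = 0\}) - b_n \,=\, q_n - 2b_n.
\end{equation}

We now use \eqref{eq:eta} to show that
\begin{equation}\label{eq:drift}
2b_n \,\leq\, L\,(q_{n-1} - q_{n+1}) \qquad \text{for all } n \geq 1.
\end{equation}
If $V$ is a union of parts of a clopen partition $\cQ$, let
\[
h_\cQ(\omega,V) \,=\, \theta^{k_\cQ(\omega)} \cdot \frac{|\{U \in \cQ : U \subseteq V \text{ and } U \text{ is active for } \omega\}|}{k_\cQ(\omega)},
\]
with $h_\cQ(\omega,V) = 0$ when $k_\cQ(\omega) = 0$. Let $M$ be any Borel measure on $Z$ that gives each $U \in \cP_n$ mass $\int h_{\cP_n}(\omega,U)\,\mathrm{d}\nu(\omega)$. Then $M(Z) = b_n$. Take $V \in \cP_0$ and $\delta \in \Sigma$. Both $V$ and $\delta V$ are unions of parts of $\cP_n$. A set $U$ is active for $\omega$ exactly when $\delta^{-1}U$ is active for $\delta^{-1}\cdot\omega$, so the invariance of $\nu$ gives
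\[
M(\delta V) - M(V) \,=\, \int \big( h_{\delta^{-1}\cP_n}(\omega,V) - h_{\cP_n}(\omega,V) \big)\,\mathrm{d}\nu(\omega).
\]
By \eqref{eq:between}, both partitions in the integrand lie between $\cP_{n-1}$ and $\cP_{n+1}$. If $k_{n-1}(\omega) = k_{n+1}(\omega)$, then both terms equal $h_{\cP_{n-1}}(\omega,V)$, and the integrand vanishes. Otherwise, both terms lie in $[0,\theta^{k_{n-1}(\omega)}]$, and
\[
\theta^{k_{n-1}(\omega)} \,\leq\, \frac{\theta^{k_{n-1}(\omega)} - \theta^{k_{n+1}(\omega)}}{1-\theta}.
\]
Thus $|M(\delta V) - M(V)| \leq (q_{n-1} - q_{n+1})/(1-\theta)$, and \eqref{eq:drift} follows from \eqref{eq:eta}.

Since $0 \leq q_n \leq 1$, collecting the coefficients of each $q_n$ yields
\[
\sum_{n=1}^N \lambda^n (q_{n-1} - q_{n+1}) \,\leq\, \lambda + \lambda^2 + (\lambda - \lambda^{-1})\sum_{n=2}^N \lambda^n q_n.
\]
Together with \eqref{eq:fourier}, \eqref{eq:drift}, and the choice of $\lambda$, this shows that
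\[
\sum_{n=1}^N \lambda^n a_n \,\geq\, \sum_{n=1}^N \lambda^n q_n \,-\, 6L \,-\, \sum_{n=2}^N \lambda^n q_n \,\geq\, -6L.
\]
It remains to divide by $\lambda + \cdots + \lambda^N \geq \lambda^N$.
\end{proof}

Now form the semidirect product $\Lambda = A \rtimes \Delta$. Its elements are written uniquely as $a\delta$, and $\delta a \delta^{-1} = \delta\cdot a$. Let
\[
R \,=\, \{s\delta : s \in S,\ \delta \in \Delta\}.
\]
Then $\one \notin R$, and $\Delta R \Delta = R$ because $S$ is $\Delta$-invariant.

\begin{lemma}\label{lemma:color}
The graph $G(\Lambda,R)$ has a homomorphism to $C_p$.
\end{lemma}
\begin{proof}
Fix $z \in Z$ and define $f \colon \Lambda \to \Z/p$ by $f(a\delta) = a(\delta z)$. For $s\delta' \in R$, we have $(s\delta')(a\delta) = (s + \delta'\cdot a)\,\delta'\delta$. The value of $f$ at this element is $s(\delta'\delta z) + a(\delta z) = f(a\delta) \pm 1$.
\end{proof}

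\section{Proof of Theorem~\ref{theo:main}}\label{sec:main}

Call a finitely supported probability measure $w$ on a group $\Gamma$ \textbf{$\epsilon$-positive} if $\psi[w] \geq -\epsilon$ for \emph{all} $\psi \in \Psi(\Gamma)$. We first find an $\epsilon$-positive measure on $R$ with small support. We then remove the weights and the short cycles.

For the first step, take
\[
\Delta \,=\, \SL_3(\Z[1/2]) \qquad \text{and} \qquad Z \,=\, \mathbb{P}^2(\Q_2),
\]
the projective plane over the $2$-adic numbers. We need three facts about this action.

First, $\Delta$ is a lattice in $\SL_3(\R) \times \SL_3(\Q_2)$, so it has Kazhdan's property (T) and is finitely generated \cite[Chapter 1]{BHV}. Let $\kappa$ be the uniform measure on a finite symmetric generating set $\Sigma \ni \one$. Property (T) provides $\rho < 1$ such that, for every unitary representation $\pi$ of $\Delta$,
\begin{equation}\label{eq:T}
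\|\pi(\kappa)^r - P\| \,\leq\, \rho^r \qquad \text{for all } r \geq 1.
\end{equation}
Here $\pi(\kappa) = \sum_\delta \kappa(\delta)\pi(\delta)$, and $P$ is the orthogonal projection onto the $\Delta$-invariant vectors.

Second, $Z$ has no invariant probability measure. Under iteration of $\operatorname{diag}(2,1,1/2)$, every point of $Z$ converges to one of the three coordinate points. An invariant probability measure would therefore be concentrated on these points. This is impossible, since their $\Delta$-orbits are infinite.

Third, there is a filtration with $\log|\cP_n| = O(n+1)$. Let $\mathcal O$ be the ring of $2$-adic integers. Every point of $Z$ is represented by a vector in $\mathcal O^3 \setminus 2\mathcal O^3$, and reduction modulo $2^n$ gives a map $Z \to \mathbb{P}^2(\Z/2^n)$. Let $\cQ_n$ be the partition into its fibers, so that $|\cQ_n| \leq 8^n$. Choose $e \geq 1$ such that all matrices in $\Sigma$ have entries in $2^{-e}\Z$. Suppose that $\delta \in \Sigma$ and that $v, v' \in \mathcal O^3 \setminus 2\mathcal O^3$ agree modulo $2^{n+2e}$, where $n \geq 1$. Then $\delta v - \delta v' \in 2^{n+e}\mathcal O^3$, while $\delta v \notin 2^{e+1}\mathcal O^3$. Hence $\delta v$ and $\delta v'$ represent points in the same part of $\cQ_n$. It follows that $\cP_n = \cQ_{2e(n+1)}$ is a filtration. Discarding finitely many terms does not affect the growth estimate.

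\begin{lemma}\label{lemma:poly}
For this action, there is $C_1 = C_1(p)$ such that, for each $0 < \epsilon < 1/2$, some $\epsilon$-positive measure on $\Lambda$ is supported on at most $\epsilon^{-C_1}$ elements of $R$.
\end{lemma}
\begin{proof}
Choose positive integers $N$ and $r$ of size $O(\log(1/\epsilon))$ with $6L\lambda^{-N} \leq \epsilon/4$ and $\rho^r \leq \epsilon/4$. The group $A_N$ has $p^{|\cP_N|}$ characters. Let $u$ be the empirical measure of
\[
m \,=\, \lceil 64\,\epsilon^{-2}\,|\cP_N| \log p \rceil
\]
independent samples from $u_N$. By Hoeffding's inequality, a given character $\omega$ of $A_N$ violates the bound $|\omega[u] - \omega[u_N]| \leq \epsilon/4$ with probability at most $2\exp(-m\epsilon^2/32) \leq 2p^{-2|\cP_N|}$. We may therefore fix $u$ so that this bound holds for every character. The restriction of any $\psi \in \Psi(A)$ to $A_N$ is a combination of characters with nonnegative coefficients of sum at most $1$. So Lemma~\ref{lemma:main} gives
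\begin{equation}\label{eq:sampled}
\psi[u] \,\geq\, -\epsilon/2 \qquad \text{for all $\Delta$-invariant } \psi \in \Psi(A).
\end{equation}

Let $w$ be the convolution $\kappa^{\ast r} \ast u \ast \kappa^{\ast r}$. Its support lies in $\Delta S \Delta = R$ and has size at most $|\Sigma|^{2r}m$, which is polynomial in $1/\epsilon$. Let $\pi$ be a unitary representation of $\Lambda$ and let $\|\xi\| \leq 1$. The function $a \mapsto \langle \pi(a)P\xi, P\xi\rangle$ is a $\Delta$-invariant element of $\Psi(A)$. Since $\pi(\kappa)$ is self-adjoint, \eqref{eq:T} and \eqref{eq:sampled} imply
\[
\re\langle \pi(w)\xi,\xi\rangle \,=\, \re\langle \pi(u)\pi(\kappa)^r\xi,\, \pi(\kappa)^r\xi\rangle \,\geq\, \re\langle \pi(u)P\xi, P\xi\rangle - 2\rho^r \,\geq\, -\epsilon. \qedhere
\]
\end{proof}

The second step works for any countable group.

\begin{lemma}\label{lemma:girth}
For every $g \geq 3$, there is $C_2$ with the following property. Let $0 < \epsilon < 1/2$, and let $w$ be an $\epsilon$-positive measure on a countable group $\Gamma_0$ with support $F_0 \not\ni \one$. Then there are $M \in \N$ and a set $F \not\ni \one$ in the free product $\Gamma = \Gamma_0 \ast \F_M$ such that $1 \leq |F| \leq (|F_0|/\epsilon)^{C_2}$ and:
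\begin{itemize}
\item $G(\Gamma,F)$ has a homomorphism to $G(\Gamma_0,F_0)$;
\item $G(\Gamma,F)$ has girth at least $g$;
\item condition \textup{(c)} of Theorem~\ref{theo:main} holds with $5\epsilon$ in place of $\epsilon$.
\end{itemize}
\end{lemma}
\begin{proof}
Set $\tau = \epsilon/|F_0|$, $D = \lceil 12/\tau^2\rceil$, and $M = \lceil 3(2D)^g/\tau\rceil$, and write $[M] = \{1,\ldots,M\}$. Select each triple $(s,i,j) \in F_0 \times [M]^2$ independently with probability $w(s)D/M$. For $U, V \subseteq [M]$, let $e_s(U,V)$ be the number of selected triples $(s,i,j)$ with $i \in U$ and $j \in V$. Its mean is $w(s)D|U||V|/M \leq DM$. By the Chernoff bound, it deviates from the mean by more than $\tau DM$ with probability at most $2\exp(-\tau^2DM/3) \leq 2\exp(-4M)$. There are $|F_0|4^M \leq M4^M$ choices of $(s,U,V)$, so with probability greater than $1/2$ no such deviation occurs.

View each selected triple $(s,i,j)$ as an edge between $i$ and $j$ in a multigraph on $[M]$. Count loops and pairs of parallel edges as cycles. The expected number of cycles of length $\ell$ is at most $(2D)^\ell$. Hence, with probability at least $2/3$, there are at most $3(2D)^g \leq \tau M$ cycles of length less than $g$. Fix an outcome with both properties, and delete an edge from each of these cycles. The set $E$ of remaining triples forms a simple graph $Q$ of girth at least $g$. Counting only the remaining triples from now on, we have
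\begin{equation}\label{eq:disc}
\left| \frac{e_s(U,V)}{DM} - w(s)\,\frac{|U|}{M}\,\frac{|V|}{M} \right| \,\leq\, 2\tau \qquad \text{for all } s,\ U,\ V.
\end{equation}
In particular, $(1-2\epsilon)DM \leq |E| \leq (1+2\epsilon)DM$.

Let $y_1, \ldots, y_M$ be free generators of $\F_M$, and define
\[
F \,=\, \{ y_j s y_i^{-1} : (s,i,j) \in E \}.
\]
The images $y_jy_i^{-1}$ of these elements in $\F_M$ are distinct and nontrivial, so $|F| = |E|$ and $\one \notin F$. The bound on $|F|$ follows from the choice of $D$ and $M$. The retraction $\Gamma \to \Gamma_0$ maps $F$ into $F_0$, so it is a graph homomorphism.

To check the girth, consider a nonempty word of length less than $g$ in $F \cup F^{-1}$ with no two consecutive letters inverse to each other. Each letter corresponds to a traversal $i \to j$ of an edge of $Q$, and its image in $\F_M$ is $y_jy_i^{-1}$. Reading from right to left, split the word into maximal segments that form walks in $Q$. Each walk is nonbacktracking and shorter than the girth of $Q$, so its first vertex $i$ differs from its last vertex $j$. The image of that segment is $y_jy_i^{-1}$. By maximality, the next segment does not start at $j$. The image of the whole word is therefore a nonempty reduced word in $\F_M$. Thus $G(\Gamma,F)$ has no cycle of length less than $g$.

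Finally, let $\Gamma \curvearrowright (X,\mu)$ be a p.m.p.\ action and let $B \subseteq X$ be measurable. Put
\[
U(x) \,=\, \{ i \in [M] : y_i\cdot x \in B \} \qquad \text{and} \qquad f(x) \,=\, |U(x)|/M,
\]
so that $\int f\,\mathrm{d}\mu = \mu(B)$. For $\sigma = y_jsy_i^{-1}$, the number $\mu(B \cap \sigma B)$ is the measure of the set of $x$ with $i \in U(x)$ and $j \in U(s\cdot x)$. By \eqref{eq:disc},
\[
\frac{1}{DM}\sum_{\sigma \in F} \mu(B \cap \sigma B) \,=\, \sum_{s \in F_0} \int \frac{e_s(U(x),U(s\cdot x))}{DM}\,\mathrm{d}\mu(x) \,\geq\, \sum_{s \in F_0} w(s)\int f(x)f(s\cdot x)\,\mathrm{d}\mu(x) \,-\, 2\epsilon.
\]
The function $s \mapsto \int f(x)f(s\cdot x)\,\mathrm{d}\mu(x) - \mu(B)^2$ is the matrix coefficient of the vector $f - \mu(B) \in L^2(X,\mu)$, so it lies in $\Psi(\Gamma_0)$. As $w$ is $\epsilon$-positive, the right-hand side above is at least $\mu(B)^2 - 3\epsilon$. Since $|F| \leq (1+2\epsilon)DM$, the average of $\mu(B \cap \sigma B)$ over $F$ is at least $\mu(B)^2 - 5\epsilon$.
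\end{proof}

To prove Theorem~\ref{theo:main}, apply Lemma~\ref{lemma:poly} and then Lemma~\ref{lemma:girth}, both with $\epsilon/5$ in place of $\epsilon$. We obtain a set $F \subseteq \Lambda \ast \F_M$ of size at most $\epsilon^{-C}$, where $C$ depends only on $p$ and $g$. It satisfies (b) and (c), and it satisfies (a) by Lemma~\ref{lemma:color}. Let $\Gamma$ be the subgroup generated by $F$. Conditions (a) and (b) clearly pass to $\Gamma$. So does (c), because every p.m.p.\ action of $\Gamma$ is a $\Gamma$-equivariant factor of the co-induced p.m.p.\ action of $\Lambda \ast \F_M$. \qed

\section{Proofs of Theorems~\ref{theo:free} and \ref{theo:amen}}

We return to an arbitrary action $\Delta \curvearrowright Z$ as in \S\ref{sec:lemma}, with the associated group $\Lambda$ and set $R$. When no bound on the support is required, a compactness argument can replace property (T).

\begin{lemma}\label{lemma:lift}
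Let $\phi \colon \Gamma_0 \to \Lambda$ be a surjective homomorphism from a countable group. For each $\epsilon > 0$, there is an $\epsilon$-positive measure on $\Gamma_0$ whose support $F_0$ lies in $\phi^{-1}(R)$. The graph $G(\Gamma_0,F_0)$ has a homomorphism to $C_p$.
\end{lemma}
\begin{proof}
Set $R' = \phi^{-1}(R)$ and $K = \phi^{-1}(\Delta)$, so that $KR'K = R'$. We claim that every $\psi \in \Psi(\Gamma_0)$ satisfies $\re\psi(\sigma) > -\epsilon$ for some $\sigma \in R'$.

Suppose not, and write $\psi(\gamma) = \langle \pi(\gamma)\xi,\xi\rangle$. Let $\xi_0$ be the unique vector of least norm in the closed convex hull of $\pi(K)\xi$. It is fixed by $K$. Put $\psi_0(\gamma) = \langle \pi(\gamma)\xi_0,\xi_0\rangle$. For $\sigma \in R'$, the number $\psi_0(\sigma)$ is a limit of convex combinations of values of $\psi$ on $K\sigma K \subseteq R'$, so $\re\psi_0(\sigma) \leq -\epsilon$. The function $\psi_0$ is invariant under left and right multiplication by $K$, and $K$ contains $\ker\phi$. Hence $\psi_0$ descends to a positive definite function on $\Lambda$ whose restriction to $A$ is a $\Delta$-invariant element of $\Psi(A)$. The real part of this restriction is at most $-\epsilon$ everywhere on $S$. This contradicts Lemma~\ref{lemma:main} for large $N$, proving the claim.

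By compactness of $\Psi(\Gamma_0)$, the claim remains true with $R'$ replaced by a finite subset $T$. The set
\[
\{ (\re\psi(\sigma))_{\sigma \in T} : \psi \in \Psi(\Gamma_0) \} \,\subseteq\, \R^T
\]
is then compact, convex, and disjoint from $(-\infty,-\epsilon]^T$. Take a linear functional that separates these two sets and is larger on the first. It is bounded above on the second, so its coefficients are nonnegative. After normalization they form the required measure. The last assertion follows by composing $\phi$ with the map from Lemma~\ref{lemma:color}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:free}]
We may assume that $\epsilon < 1/2$. Take $\Lambda$ as in \S\ref{sec:main}, and let $\Gamma_0$ be a countable free group that maps onto $\Lambda$. Lemmas~\ref{lemma:lift} and \ref{lemma:girth}, applied with $\epsilon/5$, give a finite set $F \subseteq \Gamma_0 \ast \F_M$ satisfying (a), (b), and (c). The group $\Gamma_0 \ast \F_M$ is countable and free, so it embeds in $\F_2$ and hence in $\Gamma$. Now $G(\Gamma,F)$ is a disjoint union of copies of $G(\Gamma_0 \ast \F_M, F)$, which gives (a) and (b). Condition (c) follows by restricting actions to the subgroup.
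\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:amen}]
If $\Delta$ is amenable, then so is $W$, and the nonempty compact space of proper colorings of $G(W,F)$ with $\chi(G(W,F))$ colors carries an invariant probability measure. Thus (i) implies (ii). Clearly, (ii) implies (iii).

Suppose that $\Delta$ is not amenable. It then has a finitely generated nonamenable subgroup $\Delta_0$. By a theorem of Giordano and de la Harpe \cite{GH}, every countable nonamenable group acts continuously on the Cantor set with no invariant probability measure. Use such an action of $\Delta_0$ to build $\Lambda = A \rtimes \Delta_0$ with $p = 3$. The base of the subgroup $W_0 = (\bigoplus_\N \Z/3) \wr \Delta_0$ of $W$ is a free $(\Z/3)[\Delta_0]$-module of countably infinite rank. It maps onto the countable module $A$, so $W_0$ maps onto $\Lambda$.

Given $k \geq 1$, choose $\epsilon < 1/k^2$. Let $w$ be the measure on $W_0$ provided by Lemma~\ref{lemma:lift}, and let $F$ be its support. The graph $G(W,F)$ is a disjoint union of copies of $G(W_0,F)$, so it is $3$-colorable. Suppose that $\mu$ is the law of an invariant random proper $k$-coloring of $G(W,F)$. For some color $i$, the set $B$ of colorings that assign $i$ to $\one$ has measure at least $1/k$. The function $\psi(\gamma) = \mu(B \cap \gamma B) - \mu(B)^2$ belongs to $\Psi(W_0)$ and equals $-\mu(B)^2$ on $F$. Hence $\psi[w] \leq -1/k^2 < -\epsilon$, a contradiction. Therefore $\chi_\inv(W,F) > k$, and (iii) fails.
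\end{proof}

\end{document}
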